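# Decoding random errors on curves over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an algebraic geometry code of length $n$ and designed distance $d$, on a curve of genus $g$ over a fixed field $\mathbf F_q$. We give a polynomial-time decoder that corrects $d-O\big(n/\log\frac{n}{g+1}\big)$ errors in arbitrary positions, provided the error values are random. For Tsfasman–Vlăduţ–Zink codes of rate $R$, it corrects a fraction $1-R-O(1/\log q)$ of errors, whereas the Guruswami–Sudan algorithm stops at $1-\sqrt R$. No decoder can improve the order of the term $1/\log q$.

***Décodage d'erreurs aléatoires sur les courbes.*** *Sur un corps fini fixé, nous décodons en temps polynomial les codes géométriques presque jusqu'à leur distance construite, lorsque les valeurs des erreurs sont aléatoires et que la courbe a beaucoup de points. Pour les codes de Tsfasman–Vlăduţ–Zink, la perte relative est d'ordre $1/\log q$, ce qui est optimal.*

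## 1. Introduction

This text concerns the decoding of algebraic geometry codes, obtained by evaluating a Riemann–Roch space $L(G)$ at $n$ rational points of a curve over $\mathbf F_q$. The terminology is fixed in Section 2. The interest of these codes is that $n$ can tend to infinity while $q$ stays fixed [TVZ, GaS].

Put $k=\deg G$. Classical algorithms decode up to half the designed distance $n-k$ [SV, FR]. Following Shokrollahi and Wasserman [SW], Guruswami and Sudan [GS] reached the radius $n-\sqrt{nk}$ in 1999. To our knowledge this has remained the best radius for general algebraic geometry codes, even for random errors, for which power decoding [PRS] aims at the same bound. Larger radii have been obtained by interleaving [BMS], by folding and passing to subcodes [GX], or by constructing special codes [Ex].

Here is our main result, in a simplified form.

**Theorem 1.1.** *Fix a prime power $q$. There is a randomized algorithm, running in expected polynomial time, with the following property. Take any algebraic geometry code over $\mathbf F_q$ of genus $g$, length $n>g+1$ and degree $0\le k<n$. Alter any codeword in any set of at most*
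$$n-k-\frac{150\,n}{\log\big(n/(g+1)\big)}$$
*positions, by independent and uniformly distributed nonzero errors. Then the algorithm recovers the codeword with probability at least $1-\exp(-n/q)$.*

The precise statement is Theorem 6.1. We make three comments.

First, when $q$ is a square there are curves with $n/g\to\sqrt q-1$. The relative loss in the theorem is then $O(1/\log q)$, and a loss of this order is unavoidable whatever the running time (Corollary 6.3).

Next, the hypothesis on the error values has a real role. Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] and Jeronimo [J] recently showed that Reed–Solomon codes over prime fields can be list decoded up to capacity in the worst case. They interpolate a differential equation satisfied by the message, and then use the large characteristic to enumerate its solutions. In small characteristic, lists can have superpolynomial size at a constant distance from capacity, by work of Zhu [Z] and of Alrabiah, Goyal and Guruswami [AGG]. Over a fixed field, the characteristic is always small compared with $n$.

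Finally, the result is asymptotic. We have not optimized the constants. The radius exceeds that of [GS] only when $n/g$ is a very large constant, and the running time depends badly on $q$.

We take from [BCPZZ] the local interpolation conditions on "hidden derivatives" and the idea of bounding the weight of monomials. We do not solve any differential equation. We regard the conditions as defining a vector bundle on the curve. A nearby codeword produces a subbundle of large degree in the dual bundle, and we measure how much each received symbol contributes to that degree. Random symbols contribute little. Invariance under translation by codewords then forces almost every correct symbol to contribute a lot, and this separates the two kinds of symbols.

The use of a dual interpolation system to locate random errors goes back to Coppersmith and Sudan [CS]. The invariant bundle we need is constructed by an argument in the style of Harder and Narasimhan [HN].

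## 2. The decoding problem

Throughout, $X$ is a smooth, projective, geometrically integral curve of genus $g$ over $\mathbf F_q$, with function field $K$ and canonical bundle $\omega$. We fix distinct rational points $P_1,\dots,P_n$ and a divisor $G$ of degree $k<n$ whose support avoids them. We put $\mathcal L=\mathcal O(G)$ and $L(G)=H^0(X,\mathcal L)$.

A *word* is an element of $\mathbf F_q^n$. We identify $f\in L(G)$ with the *codeword* $(f(P_i))_i$. Logarithms are natural.

**Definition 2.1.** Let $f\in L(G)$, $I\subset\{1,\dots,n\}$ and $\theta>0$. A random word $r$ is a *$\theta$-noisy version of $f$ on $I$* if:

- $r_i=f(P_i)$ for $i\notin I$;
- the $r_i$ with $i\in I$ are independent, and each takes any given value with probability at most $\theta$.

The code is given to the algorithms by a plane model of $X$, the places $P_i$ and the divisor $G$. *Polynomial time* means polynomial in $q$ and in the size of this description. We use the standard fact that arithmetic in $K$, divisors of functions, local expansions and bases of Riemann–Roch spaces can be computed in polynomial time, for functions and divisors of polynomial size (see [He]).

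The last step of our decoder is the classical algorithm of [SV], in the following form.

**Lemma 2.2.** *Let $r$ be a word, $\Sigma$ a set of positions and $0\le v\le n$ an integer. Suppose that $f\in L(G)$ differs from $r$ in at most $v$ positions of $\Sigma$, and agrees with $r$ in more than $k+v+g$ positions of $\Sigma$. Then $f$ can be computed from $r,\Sigma,v$ in polynomial time.*

*Proof.* Let $\mathcal N=\mathcal O((v+g)P_1)$. Find a nonzero pair $(\lambda,\mu)\in H^0(\mathcal N)\times H^0(\mathcal N\otimes\mathcal L)$ with $\mu(P_i)=r_i\lambda(P_i)$ for $i\in\Sigma$. One exists: by Riemann–Roch some $\lambda\ne0$ vanishes at the erroneous positions of $\Sigma$, and one can take $\mu=\lambda f$. For any such pair, $\mu-\lambda f$ has more zeros than its degree allows. Hence $\mu=\lambda f$ and $f=\mu/\lambda$. ∎

We shall also use the usual counting form of Shannon's converse.

**Lemma 2.3.** *Choose a word uniformly in a code of cardinality $q^\kappa$, and add an independent, uniformly chosen error of weight $v$. Any decoder succeeds with probability at most $q^{n-\kappa}\big/\big(\binom nv(q-1)^v\big)$.*

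*Proof.* We may assume that the decoder is deterministic. Each of the $q^n$ received words is then decoded correctly for at most one pair (codeword, error). ∎

## 3. Differential polynomials, translations, and lifting to vector bundles

From now on we work under the following hypothesis.

**Hypothesis 3.1.** An integer $c\ge100$ is given. With $m=\lfloor c\log c\rfloor$, we have
$$n\ge c^7(g+1),\qquad 2g+m\le k<n .$$

We put
$$\ell=m+3c,\qquad t_0=mk+5cn,\qquad t_1=mk+7cn .$$
The Weil bound gives $n\le(q+1)(g+1)$. We therefore have
$$4c\le m\le\ell\le c^2/8,\qquad 2gm\ell\le n,\qquad q\ge c^7-1>\ell. \tag{3.1}$$

### 3.1. Differential polynomials

Let $\mathcal D$ be the sheaf of differential operators $\mathcal L\to\mathcal O_X$ of order less than $m$ [EGA, §16]. It is locally free of rank $m$. Its filtration by order has graded pieces $\mathcal L^{-1}\otimes\omega^{-j}$ for $0\le j<m$. Given a local coordinate and a local trivialization of $\mathcal L$, the Hasse derivatives $Y_0,\dots,Y_{m-1}$ form a local basis of $\mathcal D$. Put
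$$\mathcal E=\bigoplus_{j=0}^{\ell}\operatorname{Sym}^j\mathcal D,\qquad N=\operatorname{rk}\mathcal E=\binom{m+\ell}{m}<2^{c^2}.$$
Local sections of $\mathcal E$ are polynomials $Q(Y_0,\dots,Y_{m-1})$ of degree at most $\ell$.

A monomial $Y^{\mathbf e}$ has *degree* $|\mathbf e|=\sum e_j$ and *weight* $\operatorname{wt}\mathbf e=\sum je_j$. A change of coordinate or of trivialization replaces $Y_j$ by a unit times $Y_j$ plus a combination of the $Y_i$ with $i<j$. Hence the monomials of weight at most $w$ span a well-defined subbundle $\mathcal E^{\le w}$ of $\mathcal E$. It is a successive extension of line bundles, one for each of these monomials, of degrees
$$-|\mathbf e|\,k-(2g-2)\operatorname{wt}\mathbf e. \tag{3.2}$$
We have $\mathcal E^{\le w}=\mathcal E$ for $w\ge m\ell$.

Let $f\in L(G)$. The substitutions $Y\mapsto Y(f)$ and $Y\mapsto Y-Y(f)$, for $Y$ a local section of $\mathcal D$, define respectively $\mathcal O_X$-linear maps
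$$\operatorname{ev}_f:\mathcal E\to\mathcal O_X,\qquad \tau_f:\mathcal E\to\mathcal E .$$
They satisfy $\tau_{f+f'}=\tau_f\tau_{f'}$ and $\operatorname{ev}_f\circ\tau_{f'}=\operatorname{ev}_{f-f'}$. In particular $\tau_f$ is an automorphism. A $K$-subspace $V$ of the generic fibre $\mathcal E_K$ is called *invariant* if it is stable under every $\tau_f$.

**Lemma 3.2.** *If $V\neq0$ is invariant, then $\operatorname{ev}_f|_V\ne0$ for every $f\in L(G)$.*

*Proof.* If one evaluation vanishes on $V$, then by invariance all of them do. Let $T$ be a uniformizer at $P_1$. Since $k\ge2g+m$, there are $f_0,\dots,f_{m-1}\in L(G)$ with $f_a\equiv T^a \bmod T^m$. The matrix $(Y_j(f_a))$ is the identity modulo $T$, so it is invertible over $K$.

For $0\ne Q\in V$, the function $(y_a)\mapsto\operatorname{ev}_{\sum y_af_a}(Q)$ on $\mathbf F_q^m$ is thus given by a nonzero polynomial over $K$ of degree at most $\ell<q$. Such a polynomial cannot vanish on all of $\mathbf F_q^m$. ∎

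### 3.2. Local conditions

At each $P=P_i$, fix a uniformizer $T\in K$ and trivialize $\mathcal L$ by the function $1$. Following [BCPZZ], consider
$$U=\sum_{j=0}^{m-1}(-T)^jY_j .$$
For $\xi\in\mathcal O_P$ we have
$$U(\xi)\equiv\xi(P)\pmod{T^m}. \tag{3.3}$$
Indeed, $U(1)=1$, and $U(T^a)=(1-1)^aT^a=0$ for $0<a<m$. Moreover $U$ preserves $T^m\mathcal O_P$, by the Leibniz rule.

For $y\in\mathbf F_q$, let $J_{i,y}$ be the intersection of the stalk $\mathcal E_P$ with the ideal $(U-y,\,T^m)$ of $\mathcal O_P[Y_0,\dots,Y_{m-1}]$. It contains $T^m\mathcal E_P$. By (3.3), for $f\in L(G)$,
$$\tau_f(J_{i,y})=J_{i,\,y+f(P_i)},\qquad \operatorname{ev}_f\big(J_{i,f(P_i)}\big)\subset T^m\mathcal O_P. \tag{3.4}$$

### 3.3. The bundles attached to a word

Let $V\subset\mathcal E_K$ be a subspace, and let $\mathcal V\subset\mathcal E$ be the saturated subbundle with generic fibre $V$. For a word $u$, let $\mathcal V_u\subset\mathcal V$ be the subsheaf that has stalk $\mathcal V_{P_i}\cap J_{i,u_i}$ at $P_i$ and equals $\mathcal V$ elsewhere. Define
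$$\Phi(V)=t_0\dim V+q^{-n}\sum_{u\in\mathbf F_q^n}\deg\mathcal V_u .$$
Equivalently,
$$\Phi(V)=t_0\dim V+\deg\mathcal V-\frac1q\sum_{i=1}^n\sum_{y\in\mathbf F_q}\dim_{\mathbf F_q}\frac{\mathcal V_{P_i}}{\mathcal V_{P_i}\cap J_{i,y}}. \tag{3.5}$$

**Lemma 3.3.** *For subspaces $V,V'$ and $f\in L(G)$:*

1. *$\Phi(V)\in\frac1q\mathbf Z$ and $\Phi(V)\le N(t_0+2m\ell)$;*
2. *$\Phi(\tau_fV)=\Phi(V)$;*
3. *$\Phi(V\cap V')+\Phi(V+V')\ge\Phi(V)+\Phi(V')$.*

*Proof.* The degrees (3.2) are at most $2m\ell$, so $\deg\mathcal V\le2m\ell\dim V$. Together with (3.5), this gives the first point.

By (3.4), $\tau_f$ carries the bundle attached to $(V,u)$ isomorphically onto the bundle attached to $(\tau_fV,u+f)$. This gives the second point.

For the third, fix $u$. The sum map from $\mathcal V_u\oplus\mathcal V'_u$ to the bundle attached to $(V+V',u)$ has torsion cokernel. Its kernel is the bundle attached to $(V\cap V',u)$. Take degrees and average over $u$. ∎

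## 4. Study of a generating series

The next proposition is the interpolation count of [BCPZZ], adapted to curves. Averaging over the weight bound gives a short proof with the dependence on $c$ that we need.

**Proposition 4.1.** *There is an integer $w$ with $0\le w\le m\ell$ and $\Phi(\mathcal E_K^{\le w})>0$.*

*Proof.* Let $N_w$ be the rank of $\mathcal E^{\le w}$. Let $\pi(w)$ be the number of monomials in $Y_1,\dots,Y_{m-1}$ of weight at most $w$, with no restriction on the degree.

A polynomial in $\mathcal E_{P_i}$ belongs to $J_{i,y}$ exactly when it vanishes modulo $T^m$ after the substitution
$$Y_0\mapsto y-\sum_{j\ge1}(-T)^jY_j .$$
This substitution raises the weight and the power of $T$ by equal amounts. Modulo $T^m$, it therefore sends $\mathcal E^{\le w}_{P_i}$ into the $\mathbf F_q$-span of the $T^aY^{\mathbf e}$ with $a<m$, $e_0=0$ and $\operatorname{wt}\mathbf e\le w+a$. Each colength in (3.5) is thus at most $\sum_{a<m}\pi(w+a)$.

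By (3.2), $\deg\mathcal E^{\le w}\ge-(\ell k+2gm\ell)N_w$. By (3.1), $t_0-\ell k-2gm\ell\ge cn$. Hence
$$\frac1n\,\Phi(\mathcal E^{\le w}_K)\ \ge\ cN_w-\sum_{a=0}^{m-1}\pi(w+a). \tag{4.1}$$

Put $z=\exp(-1/c)$ and $Z=\prod_{j=1}^{m-1}(1-z^j)^{-1}$. We have $\sum_{w\ge0}\pi(w)z^w=Z/(1-z)$ and
$$\sum_{a=0}^{m-1}z^{-a}=\frac{\exp(m/c)-1}{\exp(1/c)-1}<c^2 .$$
It follows that
$$\sum_{w\ge0}z^w\sum_{a=0}^{m-1}\pi(w+a)<\frac{c^2Z}{1-z}. \tag{4.2}$$

A monomial $Y^{\mathbf e}$ in $Y_1,\dots,Y_{m-1}$ can be completed by a power of $Y_0$ to a monomial of degree at most $\ell$ in $\max(0,\ell+1-|\mathbf e|)$ ways. Consequently
$$\sum_{w\ge0}N_wz^w\ \ge\ \frac1{1-z}\sum_{\mathbf e}(\ell+1-|\mathbf e|)z^{\operatorname{wt}\mathbf e}=\frac Z{1-z}\Big(\ell+1-\sum_{j=1}^{m-1}\frac{z^j}{1-z^j}\Big).$$
For $x>0$ we have $(e^x-1)^{-1}\le e^{-x/2}/x$ and $1-e^{-x}\ge x/(1+x)$. Therefore
$$\sum_{j\ge1}\frac{z^j}{1-z^j}\le c\sum_{j\ge1}\frac{z^{j/2}}j=-c\log(1-z^{1/2})\le c\log(2c+1)<c\log c+2c .$$
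Since $\ell+1>c\log c+3c$, we obtain
$$\sum_{w\ge0}cN_wz^w>\frac{c^2Z}{1-z}. \tag{4.3}$$

By (4.2) and (4.3), the right side of (4.1) is positive for some $w$. As $\mathcal E^{\le w}$ is constant for $w\ge m\ell$, we may take $w\le m\ell$. ∎

## 5. Global sections of the dual bundles

In this section $V$ is a fixed nonzero invariant subspace. We view
$$\mathcal F=\mathcal V^\vee\ \subset\ \mathcal F_u=(\mathcal V_u)^\vee\ \subset\ \mathcal F\big(m\textstyle\sum_iP_i\big)$$
as subsheaves of the constant sheaf $V^*$.

### 5.1. The excess of a symbol

For a subspace $W\subset V^*$, put $\mathcal W=W\cap\mathcal F$ and $d_u(W)=\deg(W\cap\mathcal F_u)$. With $P=P_i$, let
$$\gamma_i(W,y)=\dim_{\mathbf F_q}\big\{\varphi\in\mathcal W_P/T^m\mathcal W_P\ :\ \varphi(\mathcal V_P\cap J_{i,y})\equiv0 \bmod T^m\big\}.$$
For $y=u_i$, multiplication by $T^{-m}$ identifies this space with the stalk of $(W\cap\mathcal F_u)/\mathcal W$ at $P$. Hence
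$$d_u(W)=\deg\mathcal W+\sum_{i=1}^n\gamma_i(W,u_i). \tag{5.1}$$

Define the *excess*
$$\varepsilon_i(W,y)=\gamma_i(W,y)-\min_{y'\in\mathbf F_q}\gamma_i(W,y').$$
It lies between $0$ and $m\dim W$. By (5.1), any two words $u,u'$ satisfy
$$d_u(W)-d_{u'}(W)\le\sum_{i:\ u_i\ne u_i'}\varepsilon_i(W,u_i). \tag{5.2}$$

The first point of the next lemma uses a determinant argument familiar from the theory of subspace designs [GK]. It is essential for us that its bound does not involve $N$.

**Lemma 5.1.**

1. *We have $\sum_{y\in\mathbf F_q}\varepsilon_i(W,y)\le\ell m\dim W$.*
2. *If $W\subset W'$, then $\varepsilon_i(W,y)\le\varepsilon_i(W',y)+m(\dim W'-\dim W)$.*

*Proof.* Choose $f\in L(G)$ with $f(P)=1$. For $y\in\mathbf F_q$, write $\tau_{yf}=\sum_{a=0}^{\ell}y^a\tau^{(a)}$, where the $\tau^{(a)}$ are endomorphisms of $\mathcal E$ independent of $y$. Since $q>\ell$, each $\tau^{(a)}$ is an $\mathbf F_q$-linear combination of the $\tau_{yf}$. It therefore preserves $\mathcal V$.

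Let $Q_1,\dots,Q_s$ generate the $\mathcal O_P$-module $\mathcal V_P\cap J_{i,0}$. By (3.4), their images under $\tau_{yf}$ generate $\mathcal V_P\cap J_{i,y}$. So $\gamma_i(W,y)$ is the dimension of the kernel of the $\mathbf F_q$-linear map
$$M(y):\mathcal W_P/T^m\mathcal W_P\to(\mathcal O_P/T^m)^s,\qquad\varphi\mapsto\big(\varphi(\tau_{yf}Q_b)\big)_b .$$
Its matrix has $m\dim W$ columns, and its entries are polynomials in $y$ of degree at most $\ell$.

Let $\nu$ be the rank of this matrix over the rational function field $\mathbf F_q(y)$, and choose a nonzero minor of size $\nu$. This minor has degree at most $\ell\nu\le\ell m\dim W$. At each $y_0\in\mathbf F_q$ it vanishes to order at least $\nu-\operatorname{rk}M(y_0)$, which is at least $\varepsilon_i(W,y_0)$. This proves the first point.

Since $\mathcal W$ is saturated in $\mathcal W'$, the space $\mathcal W_P/T^m$ embeds in $\mathcal W'_P/T^m$ with codimension $m(\dim W'-\dim W)$. Hence, for every $y$,
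$$0\le\gamma_i(W',y)-\gamma_i(W,y)\le m(\dim W'-\dim W).$$
The second point follows. ∎

### 5.2. Spans of global sections

For a word $u$ and an integer $t$, let $W_t(u)\subset V^*$ be the $K$-span of $H^0(\mathcal F_u(-tP_1))$. It decreases as $t$ increases.

For a set $B$ of positions, let $\mathcal F_{u,B}$ be the sheaf that equals $\mathcal F(m\sum_{i\in B}P_i)$ at the points of $B$ and $\mathcal F_u$ elsewhere. Let $W_t(u,B)$ be the $K$-span of $H^0(\mathcal F_{u,B}(-tP_1))$. *This space does not depend on the symbols $u_i$ with $i\in B$.*

**Lemma 5.2.**

1. *We have $d_u(W_t(u))\ge t\dim W_t(u)$.*
2. *If $W_t(u)=0$, then $d_{u+f}(W)\le(t+g)\dim W$ for all $f\in L(G)$ and all $W\subset V^*$.*
3. *If a codeword agrees with $u$ in at least $a$ positions, then $W_{ma-g}(u)\ne0$.*
4. *If $\Delta\ge m|B|+g$, then $W_t(u)\subset W_t(u,B)\subset W_{t-\Delta}(u)$.*

*Proof.* (1) A basis of $W_t(u)$ made of global sections gives an injection of $\mathcal O(tP_1)^{\dim W_t(u)}$ into $W_t(u)\cap\mathcal F_u$, which has the same rank.

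(2) The map $\tau_f$ identifies $\mathcal V_u$ with $\mathcal V_{u+f}$. Thus $\mathcal F_{u+f}(-tP_1)$ has no nonzero section, and neither has its subbundle with generic fibre $W$. Riemann–Roch gives $d_{u+f}(W)+(1-g-t)\dim W\le0$.

(3) Suppose that $f$ agrees with $u$ on a set $A$ of cardinality $a$. By (3.4), $\operatorname{ev}_f$ maps $\mathcal V_u$ into $\mathcal O(-m\sum_{i\in A}P_i)$. It is nonzero by Lemma 3.2. The divisor $m\sum_{i\in A}P_i-(ma-g)P_1$ has degree $g$, so its Riemann–Roch space contains some $\xi\neq0$. Then $\xi\operatorname{ev}_f$ is a nonzero section of $\mathcal F_u(-(ma-g)P_1)$.

(4) The first inclusion is clear. For the second, take a nonzero $\xi\in L(\Delta P_1-m\sum_{i\in B}P_i)$. Multiplication by $\xi$ maps $\mathcal F_{u,B}(-tP_1)$ into $\mathcal F_u(-(t-\Delta)P_1)$ and does not change $K$-spans. ∎

### 5.3. Scores of random symbols

Put $\Delta=\lfloor n/c^2\rfloor$. Call an integer $t$ *admissible* for $u$ if $t_1\le t\le3mn$ and $W_t(u)\neq0$. Note that $t_1\le 3mn$ by (3.1).

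For admissible $t$, there is an integer $j$ with $0\le j<c^3$ such that
$$\dim W_{t-(j+1)\Delta}(u)\le(1+1/c)\dim W_{t-j\Delta}(u). \tag{5.3}$$
Otherwise we would obtain a subspace of $V^*$ of dimension at least $(1+1/c)^{c^3}\ge2^{c^2}>N$. Take the least such $j$, and put $W[u,t]=W_{t-j\Delta}(u)$. This space is nonzero, and Lemma 5.2(1) gives
$$d_u(W[u,t])\ge(t-cn)\dim W[u,t]. \tag{5.4}$$
The *score* of position $i$ is
$$x_i(u,t)=\frac{\varepsilon_i(W[u,t],u_i)}{m\dim W[u,t]}\in[0,1].$$

**Proposition 5.3.** *Let $u$ be a $c^{-4}$-noisy version of a codeword on a set $I$. With probability at least $1-\exp(-n/c^6)$, every $t$ admissible for $u$ satisfies*
$$\sum_{i\in I}x_i(u,t)\le\frac{4n}c .$$

*Proof.* Let $b=\lfloor n/c^4\rfloor$, and partition the positions into blocks of sizes between $b$ and $2b$. By (3.1) and Hypothesis 3.1, each block $B$ satisfies $m|B|+g\le\Delta$.

Fix a block $B$ and an integer $s\in[0,3mn]$. Condition on the symbols outside $B$. This determines $W'=W_s(u,B)$. Call $i\in B\cap I$ *bad at level $s$* if
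$$\varepsilon_i(W',u_i)>\frac mc\dim W' .$$
By Lemma 5.1(1), at most $c\ell$ values of $u_i$ make $i$ bad. These events are conditionally independent, and each has probability at most $\ell/c^3\le1/(8c)$. With $\nu=\lceil|B|/c\rceil$, the probability that at least $\nu$ of them occur is at most
$$\binom{|B|}\nu(8c)^{-\nu}\le(e/8)^\nu\le\exp(-b/c).$$

There are at most $n^3$ pairs $(B,s)$. Since $n\ge c^7$,
$$n^3\exp(-b/c)\le n^3\exp\big(-n/(2c^5)\big)\le\exp(-n/c^6).$$
Outside an event of this probability, there are at most $n/c$ bad positions at each level.

Now let $t$ be admissible. Write $W=W[u,t]=W_s(u)$, where $s=t-j\Delta\in[0,3mn]$, and put $\rho=\dim W$. For each block $B$, Lemma 5.2(4) and (5.3) show that $W_s(u,B)$ contains $W$ and has dimension at most $(1+1/c)\rho$. If $i\in I$ is not bad at level $s$, Lemma 5.1(2) gives
$$\varepsilon_i(W,u_i)\le\frac mc\Big(1+\frac1c\Big)\rho+\frac{m\rho}c\le\frac{3m\rho}c .$$
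These positions contribute at most $3n/c$ to the sum of the scores. The bad positions contribute at most $n/c$. ∎

## 6. The main result

A *certificate* is a pair $(V,u^0)$, where $V$ is a nonzero invariant subspace and $u^0$ is a word with $W_{t_1}(u^0)=0$. It is computed once for the code, independently of the word to be decoded.

Given a certificate and a received word $r$, the *decoder* performs the following steps. It reports failure if one of them is impossible.

1. Find the largest $t$ that is admissible for $r$.
2. Compute $\Sigma=\{i: x_i(r,t)\ge1/2\}$.
3. Apply the algorithm of Lemma 2.2 to $r$ and $\Sigma$, with $v=\lfloor8n/c\rfloor$.

**Theorem 6.1.** *Assume Hypothesis 3.1.*

1. *A certificate exists.*
2. *Fix a certificate. Let $f\in L(G)$, and let $r$ be a $c^{-4}$-noisy version of $f$ on a set $I$ with*
$$|I|\le n-k-\frac{19\,n}{\log c}.$$
*Then the decoder returns $f$ with probability at least $1-\exp(-n/c^6)$.*
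3. *For fixed $c$, a certificate can be found in expected polynomial time, and the decoder runs in polynomial time.*

We first draw the consequences.

**Corollary 6.2.** *Theorem 1.1 holds.*

*Proof.* Put $\Lambda=\log(n/(g+1))$. We may assume that $\Lambda\ge150$, since otherwise the stated radius is negative. Take
$$c=\Big\lfloor\Big(\frac{n-1}{g+1}\Big)^{1/7}\Big\rfloor .$$
Then $\log c\ge\Lambda/7-1$, so $c\ge100$ and $19/\log c\le141/\Lambda$. Moreover $c^7\le q+1$. Thus $c$ is bounded in terms of $q$, and uniform nonzero errors are $c^{-4}$-noisy.

If $k\ge2g+m$, apply Theorem 6.1 directly. Otherwise, first delete the position $P_n$ and replace $G$ by $G+(2g+m-k)P_n$. This lowers the radius by at most $2g+m+1\le9n/\Lambda$. In both cases the failure probability is at most $\exp(-(n-1)/c^6)\le\exp(-n/q)$. ∎

The *$q$-ary symmetric channel* with parameter $\sigma$ adds a uniform nonzero error to each symbol independently, with probability $\sigma$. For every square $q$ and every $0<R<1-1/(\sqrt q-1)$, there are sequences of algebraic geometry codes with
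$$n\to\infty,\qquad n/g\to\sqrt q-1,\qquad \dim L(G)/n\to R \tag{6.1}$$
by [TVZ, GaS]. Put $h(R)=-R\log R-(1-R)\log(1-R)$.

**Corollary 6.3.** *Let $0<R<1$ and $0<\beta<h(R)$. For every sufficiently large square $q$ and every sequence of codes satisfying (6.1), the following hold on the $q$-ary symmetric channel.*

1. *If $\sigma=1-R-301/\log q$, the codes can be decoded in expected polynomial time, with failure probability exponentially small in $n$.*
2. *If $\sigma=1-R-\beta/\log q$, the probability that any given decoder recovers a uniformly chosen codeword tends to $0$.*

*Proof.* For large $q$, Riemann–Roch gives $k/n\to R+1/(\sqrt q-1)$, and
$$\frac1{\sqrt q-1}+\frac{150}{\log(\sqrt q-1)}<\frac{301}{\log q}.$$
The first point follows from Theorem 1.1, by conditioning on the set of errors and applying Chernoff's bound to its size.

For the second point, condition on the number of errors, which is $(\sigma+o(1))n$ with probability tending to $1$. The logarithm of the bound in Lemma 2.3, divided by $n$, tends to
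$$\beta+\sigma\log\frac q{q-1}-h(\sigma).$$
As $q\to\infty$, this quantity tends to $\beta-h(R)<0$. ∎

Table 1 compares the fractions of random errors corrected for these codes, in the limit of large $q$.

| Rate | Half the designed distance | Guruswami–Sudan | Corollary 6.3 |
|---|---|---|---|
| $1/4$ | 0.375 | 0.500 | 0.750 |
| $1/2$ | 0.250 | 0.293 | 0.500 |
| $3/4$ | 0.125 | 0.134 | 0.250 |

*Table 1.*

**Remark 6.4.** Theorem 6.1 has no worst-case list-decoding analogue in the same generality. By [AGG, Theorem 1.1], there are codes of genus $0$ and rate $1/4$ in characteristic $2$ for which $n^{\Omega(\log n)}$ codewords agree with a single word in $(1/2-o(1))n$ positions.

The first two points of Theorem 6.1 are proved in the next section. The third is proved in the appendix.

## 7. Proof of Theorem 6.1

### 7.1. Proof of point 1

Start with a subspace $V$ such that $\Phi(V)>0$, as provided by Proposition 4.1. Fix a basis of $L(G)$ over the prime field, and repeat the following.

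**(a)** Suppose that $\tau_fV\ne V$ for some $f$ in this basis. If $\Phi(V\cap\tau_fV)>\Phi(V)$, replace $V$ by $V\cap\tau_fV$. Otherwise replace $V$ by $V+\tau_fV$. In the second case the dimension increases, and Lemma 3.3 shows that $\Phi$ does not decrease.

**(b)** If there is no such $f$, then $V$ is invariant. Choose a new uniformly random word $u$. If $W_{t_1}(u)=0$, output $(V,u)$. Otherwise put $W=W[u,t_1]$, and let $V'\subset V$ be its annihilator. Replace $V$ by $V'$ if $\Phi(V')>\Phi(V)$.

Every replacement increases the pair $(\Phi(V),\dim V)$ in lexicographic order. In particular $\Phi(V)$ stays positive, so $V$ stays nonzero and any output is a certificate. By Lemma 3.3(1), the number of replacements is at most
$$qN^2(t_0+2m\ell). \tag{7.1}$$

We claim that each execution of (b) gives an output or a replacement with probability at least $1/2$. The word $u$ is a $c^{-4}$-noisy version of $0$ on all positions. Suppose that $W_{t_1}(u)\ne0$ and that the conclusion of Proposition 5.3 holds. Put $\rho=\dim W$. By (5.2) and (5.4), every word $u'$ satisfies
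$$d_{u'}(W)\ge\Big(t_1-cn-\frac{4mn}c\Big)\rho>t_0\rho,$$
because $t_1-t_0=2cn$ and $4m<c^2$.

The bundle $W\cap\mathcal F_{u'}$ is dual to $\mathcal V_{u'}/\mathcal V'_{u'}$. Hence $d_{u'}(W)=\deg\mathcal V'_{u'}-\deg\mathcal V_{u'}$, and
$$\Phi(V')-\Phi(V)=q^{-n}\sum_{u'}d_{u'}(W)-t_0\rho>0 .$$
This proves the claim. The procedure therefore ends with probability $1$, and its expected number of steps is bounded by a constant times (7.1). ∎

### 7.2. Proof of point 2

Let $A$ be the complement of $I$, and put $a=|A|$. Thus
$$a\ge k+\frac{19\,n}{\log c}. \tag{7.2}$$
We have $t_1\le ma-g\le3mn$. By Lemma 5.2(3), the integer $ma-g$ is admissible for $r$. The decoder therefore finds some $t\ge ma-g$.

Put $W=W[r,t]$, $\rho=\dim W$ and $x_i=x_i(r,t)$. By (5.4),
$$d_r(W)\ge(ma-g-cn)\rho. \tag{7.3}$$
By Proposition 5.3, with probability at least $1-\exp(-n/c^6)$,
$$\sum_{i\in I}x_i\le\frac{4n}c. \tag{7.4}$$
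We show that the decoder returns $f$ whenever (7.4) holds.

Let $S\subset A$ consist of $k-2g$ positions whose scores are the largest in $A$. The divisor $G-\sum_{i\in S}P_i$ has degree $2g$, so the evaluation map $L(G)\to\mathbf F_q^S$ is surjective. Choose $f'\in L(G)$ such that $u^0+f'$ agrees with $r$ on $S$. Since $(V,u^0)$ is a certificate, Lemma 5.2(2) gives
$$d_{u^0+f'}(W)\le(mk+7cn+g)\rho. \tag{7.5}$$
That lemma holds for all $W$ and $f'$, so their dependence on $r$ causes no difficulty.

Subtract (7.5) from (7.3), apply (5.2), and divide by $m\rho$. This gives
$$\sum_{i\notin S}x_i\ge a-k-\frac{8cn+2g}m .$$
Since $|A\setminus S|=a-k+2g$, we deduce from (7.4) that
$$\sum_{i\in A\setminus S}(1-x_i)\le2g+\frac{8cn+2g}m+\frac{4n}c\le\frac{9n}{\log c}. \tag{7.6}$$
The last inequality uses $8c/m\le8.1/\log c$, $4/c\le0.2/\log c$ and $g\le n/c^7$.

By (7.6), at most $18n/\log c$ positions of $A\setminus S$ have score less than $1/2$. By (7.2), these are not all the positions of $A\setminus S$. The choice of $S$ then implies that every position of $S$ has score at least $1/2$. Hence
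$$|\Sigma\cap A|\ge a-\frac{18n}{\log c}\ge k+\frac n{\log c}>k+\frac{8n}c+g .$$
On the other hand, (7.4) gives $|\Sigma\cap I|\le8n/c$. The hypotheses of Lemma 2.2 are satisfied, and the decoder returns $f$. ∎

## 8. Appendix: proof of the third point of Theorem 6.1

Here $c$ is fixed, so $m$, $\ell$ and $N$ are constants. Section 7.1 bounds the expected number of steps in the search for a certificate, and the decoder examines $O(n)$ values of $t$. It remains to check that each step takes polynomial time and that the successive subspaces $V$ have polynomial size.

**Coordinates.** Let $x$ be a separating coordinate of the plane model. The monomials in the Hasse derivatives with respect to $x$ identify $\mathcal E_K$ with $K^N$. Hasse derivatives of order less than $m$ are computed by solving the plane equation at $x+\zeta$ modulo $\zeta^m$. This gives the matrices of the $\tau_f$.

The monomials form a local basis of $\mathcal E$ away from the poles of $x$ and the supports of $G$ and $\operatorname{div}(dx)$. At any given place, a local basis is obtained from a uniformizer and a local generator of $\mathcal L$, by the chain rule and the Leibniz rule. This takes a bounded number of operations in $K$. In particular $\mathcal E\subset\mathcal O(D_0)^N$ for an effective divisor $D_0$ of polynomial degree.

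**Size of the subspaces.** We store $V$ by its reduced row echelon basis. Every subspace retained in Section 7.1 has $\Phi(V)>0$, and hence $\deg\mathcal V>-Nt_0$.

The entries of the echelon basis are ratios of Plücker coordinates. These coordinates are sections of the line bundle $(\det\mathcal V)^{-1}\otimes\mathcal O((\dim V)D_0)$. So the entries are functions of degree at most $N(t_0+\deg D_0)$, and they have polynomial size throughout the procedure.

**Local computations.** Outside a computable set of places of polynomial total degree, the echelon basis is a local basis of $\mathcal V$. Enlarge this set to contain the $P_i$. At each of its places, we obtain local bases of $\mathcal V$, $\mathcal V_u$ and their duals by linear algebra of bounded size, over the local ring or its quotient by $T^m$.

This gives $\deg\mathcal V$ and the colengths in (3.5), and hence $\Phi(V)$. Given a basis of a subspace $W\subset V^*$, the same operations give the $nq$ numbers $\gamma_i(W,y)$, and hence the scores.

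**Global sections.** Write an element of $V^*$ in the basis dual to the echelon basis. The local bases just computed provide a divisor $D$ of polynomial size such that every section of $\mathcal F_u(-tP_1)$, for $0\le t\le3mn$, has its coordinates in $L(D)$.

Inside $L(D)^{\dim V}$, these sections are cut out by polynomially many $\mathbf F_q$-linear conditions on local expansions. We solve this system and extract a maximal $K$-independent subset from a basis of its solutions. This gives a basis of $W_t(u)$ in polynomial time. Together with Lemma 2.2, this completes the proof. ∎
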